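\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\id}{\operatorname{id}}
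\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Unbounded quasiperiodic eigenfunctions]
{Failure of the Schr\"odinger Conjecture for smooth potentials
with two frequencies}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We construct two-frequency quasiperiodic Schr\"odinger operators that have
absolutely continuous spectrum, but no bounded generalized eigenfunction at
almost every energy of its essential support. The potential can be
arbitrarily small, with any subexponential rate of decay of its Fourier
coefficients.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the quasiperiodic Schr\"odinger operator
\begin{equation}
(H_\theta u)_n=u_{n+1}+u_{n-1}+v(\theta+n\alpha)u_n
\end{equation}
on $\ell^2(\Z)$. Here $v$ is a real function on $\T^d=\R^d/\Z^d$, and
$\alpha\in\T^d$ is called \emph{nonresonant} if $k\cdot\alpha\notin\Z$ for
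all nonzero $k\in\Z^d$. The solutions of $H_\theta u=Eu$, or generalized
eigenfunctions, are propagated by the cocycle
\begin{equation}
(\theta,\xi)\mapsto(\theta+\alpha,A(E,\theta)\xi),\qquad
A(E,\theta)=\begin{pmatrix}E-v(\theta)&-1\\1&0\end{pmatrix}.
\end{equation}
Let $\cZ=\cZ(\alpha,v)$ be the set of energies at which its Lyapunov exponent
vanishes. For nonresonant $\alpha$, this set is an essential support of the
absolutely continuous spectrum.

The Schr\"odinger Conjecture (see \cite{MMG,A}) predicts that the generalized
eigenfunctions are bounded for almost every $E\in\cZ$. It was stated for
general potentials, and in that generality Avila \cite{A} disproved it. His
example is almost periodic, but it is not given by a smooth function on a
finite dimensional torus. For such functions, all the results known to us
support the conjecture. We show that it fails as soon as there are two
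frequencies.

\begin{thm}\label{smooth}
There exist a nonresonant $\alpha\in\T^2$ and $v\in C^\infty(\T^2,\R)$ such
that $\cZ$ has positive measure and, for every $\theta$ and almost every
$E\in\cZ$, every nonzero solution of $H_\theta u=Eu$ is unbounded.
\end{thm}

With one frequency, the conjecture follows from a dichotomy: for almost every
energy, either the Lyapunov exponent is positive or the cocycle is conjugate
to a cocycle of rotations. This is due to Avila and Krikorian \cite{AK} for
almost every $\alpha$, and to Avila, Fayad and Krikorian \cite{AFK} for every
irrational $\alpha$ and analytic $v$. It was extended to Gevrey potentials in
\cite{CGYZ}; for the smooth case see \cite{FK,AF}. With two frequencies it is
false.

\begin{thm}\label{dichotomy}
There exist a nonresonant $\alpha\in\T^2$ and a potential $v$, lying in every
Gevrey class of exponent larger than $1$, such that for a positive measure
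set of energies the cocycle has zero Lyapunov exponent and is not
continuously conjugate to a cocycle of rotations.
\end{thm}

Let us recall what is known about small analytic potentials with several
frequencies. For Diophantine $\alpha$ the conjecture follows from Eliasson's
Theorem \cite{E}. For certain Liouvillean $\alpha$, Hou, Wang and Zhou
\cite{HWZ} found a positive measure set of energies with bounded
eigenfunctions. They also report an example of Avila and Jitomirskaya with no
absolutely continuous spectrum, in which the conjecture holds vacuously. Our
task is to make the eigenfunctions grow while keeping the absolutely
continuous spectrum.

Here is the precise result. Fix a nondecreasing function
$w:[0,\infty)\to[0,\infty)$ with $w(t)/t\to0$ as $t\to\infty$. Let $\cV$ be
the Banach space of real functions on $\T^2$ such that
\[
\|v\|_w=\sum_{k\in\Z^2}|\hat v(k)|e^{w(|k|)}<\infty.
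\]

\begin{thm}\label{main}
Let $\varepsilon>0$. Every nonempty open subset of $\T^2$ contains a
nonresonant $\alpha$ for which there is $v\in\cV$, with
$\|v\|_w<\varepsilon$, such that
\begin{enumerate}
\item $|\cZ|>4-\varepsilon$,
\item for every $\theta\in\T^2$ and almost every $E\in\cZ$, every nonzero
solution of $H_\theta u=Eu$ is unbounded on each half-line.
\end{enumerate}
\end{thm}

\noindent{\it Proof of Theorems \ref{smooth} and \ref{dichotomy}.}
Take $w(t)=t/\ln(e+t)$, so that $\cV$ is contained in every Gevrey class of
exponent larger than $1$. A continuous conjugacy to rotations would make all
solutions bounded. \qed

\medskip

The proof of Theorem \ref{main} rests on two borrowed ideas. The first is the
balance of loss and gain found in \cite{A}. Suppose that a periodic operator
is modified so that its bands are cut into many short ones, separated by gaps
of relative length $\eta$. A proportion $O(\eta)$ of the spectrum is lost.
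But, because of the energies close to the new band edges, the logarithm of
the size of the eigenfunctions gains about $\eta\ln(1/\eta)$ on average. This
has to be repeated many times with the same $\eta$, whereas smoothness only
allows perturbations that become extremely small as the period grows.

The second is the ``cheap trick'' of \cite{FK}, in the exponential form that
drives the scheme of \cite{AFK}. If a rational frequency is moved by $1/T$,
an elliptic analytic cocycle remains conjugate to rotations up to an error
$e^{-cT}$, with no arithmetic condition. In \cite{AFK} this leads to bounded
eigenfunctions. We use it to make sure that an exponentially small
perturbation of our choice is still the dominant non-Abelian term.

What is new is a way to amplify that perturbation. The motion of one
coordinate creates resonances at spacing of order $1/T$ in the energy. The
other coordinate moves exponentially slowly, and drags the rotation number
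across them. A slow crossing magnifies the perturbation, and we tune the
speed so that the outcome has size $\eta$.

\subsection{Further remarks}

\subsubsection{The number of frequencies}
The crossing requires Birkhoff sums of the rotation angle that vary by more
than a half turn with the phase. With one frequency, this is what the
Denjoy--Koksma type estimates of \cite{AFK} exclude. The failure of such
estimates on $\T^2$ goes back to Yoccoz \cite{Y}. Our results extend to every
$d\geq2$ by adding variables on which $v$ does not depend.

\subsubsection{Analytic potentials}
Theorem \ref{main} includes quasianalytic classes, but it does not reach the
analytic one. Each step adds a trigonometric polynomial of degree $O(T)$ and
size $e^{-cT}$, and $c$ deteriorates from one step to the next.

\begin{problem}
Does the Schr\"odinger Conjecture hold for every analytic $v$ and every
nonresonant $\alpha\in\T^2$?
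\end{problem}

We make no claim about Diophantine frequencies, and we do not claim that the
spectrum of our examples is purely absolutely continuous.

\section{Notations and preliminaries}

\subsection{Kotani theory}
We write $A^{(n)}(E,\theta)$, $n\in\Z$, for the matrices of the iterates of
the cocycle, and
$L(E)=\inf_{n\geq1}\frac1n\int\ln\|A^{(n)}(E,\theta)\|d\theta$. Let $\alpha$
be nonresonant and $v$ continuous. Then $\cZ=\{L=0\}$ is an essential support
of the absolutely continuous spectrum of every $H_\theta$ \cite{K,S,LS}, and
\begin{equation}\label{kotani}
\int_{\cZ}\|A^{(n)}(E,\theta)\|\,dE\leq4\pi
\qquad\text{for all } n,\theta.
\end{equation}
For almost every $\theta$ this is a consequence of \cite{DeS}, recorded in
\cite[\S1.1]{A}. It extends to all $\theta$ by continuity.

\subsection{Moving frames}
Let $d$ be the hyperbolic distance in the upper half-plane $\HH$. For
$\mu\in\HH$ and $\phi\in\R$ set
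\[
B(\mu)=\frac1{\sqrt{2\Im\mu}}\begin{pmatrix}\mu&\bar\mu\\1&1\end{pmatrix},
\quad
R_\phi=\begin{pmatrix}e^{i\phi}&0\\0&e^{-i\phi}\end{pmatrix},
\quad
\cN=i\begin{pmatrix}1&1\\-1&-1\end{pmatrix}.
\]
We call $R_\phi$ a rotation. The matrix $B(i)$ is unitary, and
$B(\mu)B(i)^{-1}$ is an element of $\SL(2,\R)$ sending $i$ to $\mu$. Hence
$\|B(\mu)^{\pm1}\|^2=e^{d(\mu,i)}$. A computation gives, for real $t$ and
$W$,
\begin{equation}\label{frame}
\begin{pmatrix}t-W&-1\\1&0\end{pmatrix}B(\mu)
=B\Big(t-\frac1\mu\Big)
\Big(\id+W\frac{|\mu|^2}{2\Im\mu}\cN\Big)R_{\arg\mu}.
\end{equation}

Let $X\in\SL(2,\R)$, and let $(a,b)$ be the first row of
$B(\mu)^{-1}XB(\mu)\in\mathrm{SU}(1,1)$. Then $X$ is elliptic if and only if
$|b|<|\Im a|$. In that case the distance $r$ from $\mu$ to the fixed point of
$X$ satisfies
\begin{equation}\label{fixed}
\tanh r=|b|/|\Im a|.
\end{equation}

We will use without comment the following consequence of expanding a product.
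If all products of consecutive matrices $X_j$ have norm at most $2$, and
$\sum\|X_j'-X_j\|\leq\sigma$, then corresponding products of the $X_j$ and of
the $X'_j$ differ by at most $2(e^{2\sigma}-1)$.

\subsection{Periodic pairs}\label{periodic}
A \emph{periodic pair} $(\alpha,v)$ consists of $\alpha\in\Q^2/\Z^2$ and a
real trigonometric polynomial $v$. Closeness of pairs always refers to
$\T^2\times\cV$. The weight $w$ matters only through one fact: trigonometric
polynomials of degree $O(T)$ and supremum norm $O(e^{-cT})$, $c>0$, tend to
$0$ in $\cV$ as $T\to\infty$. This is unaffected by a fixed change of
coordinates in $\GL(2,\Z)$.

Let $q$ be the order of $\alpha$. Let $\cE$ and $\cH$ be the open sets of
energies at which $\max_\theta|\tr A^{(q)}(E,\theta)|$ is, respectively, less
than $2$ and greater than $2$. An \emph{admissible set} is a finite union of
compact intervals contained in $\cE$ (points are allowed). A non-strict real
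analytic inequality defines an admissible subset of an admissible set.

For $E\in\cE$, let $m(E,\theta)\in\HH$ be the fixed point of
$A^{(q)}(E,\theta)$. It is real analytic and, dropping $E$ from the notation,
\[
m(\theta+\alpha)=E-v(\theta)-1/m(\theta).
\]
Define
\begin{gather*}
\phi=\arg m\in(0,\pi),\qquad g=\frac{|m|^2}{2\Im m},\qquad
\rho(E,\theta)=\frac1q\sum_{n=0}^{q-1}\phi(E,\theta+n\alpha),\\
\bar g(E)=\int_{\T^2}g\,d\theta,\qquad
\Phi(E)=\max_\theta d(m(E,\theta),i),\qquad
I(Z)=\int_Ze^{-\Phi}\,dE.
\end{gather*}
The objects attached to a pair $(\alpha',v')$ are denoted $m'$, $\Phi'$,
$I'$, and so on.

Since $g(\theta-\alpha)=1/(2\Im m(\theta))$, we have
\begin{equation}\label{gg}
g(\theta)g(\theta-\alpha)\geq\tfrac14,\qquad
g(\theta)+g(\theta-\alpha)=\cosh d(m(\theta),i).
\end{equation}
By \eqref{frame}, $\tr A^{(q)}=2\cos q\rho$. Taking $W$ constant in
\eqref{frame} and differentiating the trace, we get
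\begin{equation}\label{drho}
-\partial_E\rho(E,\theta)=\frac1q\sum_{n=0}^{q-1}g(E,\theta+n\alpha)
\geq\frac12.
\end{equation}
The Floquet solutions have $(u_0,u_{-1})=(m,1)$ and $(\bar m,1)$, so on $\cE$
the spectral measure of $H_\theta$ and $\delta_0$ has density $g/\pi$.
Therefore, using \eqref{gg},
\begin{equation}\label{parseval}
\int_\cE g(E,\theta)\,dE\leq\pi,\qquad
\int_\cE\frac{dE}{g(E,\theta)}\leq4\pi,\qquad |\cE|\leq2\pi.
\end{equation}
Let $\nu$ be the average over $\theta$ of these spectral measures. It is a
probability measure with density $\bar g/\pi$ on $\cE$. It depends weakly
continuously on $(\alpha,v)$, because its moments are continuous.

\section{Slowly varying cocycles}

\subsection{The elliptic case}
The next statement is a version, on $\T^2$ and in terms of invariant
sections, of \cite[Proposition 4.1]{AFK}. It is proved by the same iteration.

\begin{prop}\label{cheap}
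Let $Z$ be admissible for a periodic pair $(\alpha,v)$. There are $c>0$ and a
complex neighborhood $\Delta$ of $Z\times\T^2$ such that, for every small
nonzero $\delta\in\R^2$, there is a holomorphic function $m_\delta$ on
$\Delta$ with
\[
m_\delta=m+O(|\delta|),\qquad
m_\delta(\theta+\alpha+\delta)=E-v(\theta)-\frac1{m_\delta(\theta)}
+O(e^{-c/|\delta|}).
\]
\end{prop}

\begin{proof}
Let $\Delta_h=\{\operatorname{dist}(E,Z)<h,\ |\Im\theta|<h\}$, with supremum
norm $\|\cdot\|_h$. For real arguments,
$\Pi=\prod_{n=0}^{q-1}m(\theta+n\alpha)^{-2}$ equals $e^{-2iq\rho}\neq1$. Fix
$h$ such that $m^{\pm1}$ and $(1-\Pi)^{-1}$ are holomorphic and bounded on
$\Delta_{2h}$. Let
\[
\cL z=z(\cdot+\alpha)-m^{-2}z,\qquad
\cF(\mu)=\mu(\cdot+\alpha+\delta)-E+v+1/\mu.
\]
Iterating the equation $\cL z=f$ over a period expresses $(1-\Pi)z$ in terms
of $f$. So $\cL$ is invertible on the bounded holomorphic functions on each
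$\Delta_{h'}$, $h'\leq h$, and $\|\cL^{-1}\|\leq C_0$ with $C_0$ independent
of $h'$.

Set $\mu_0=m$, $z_j=-\cL^{-1}\cF(\mu_j)$ and $\mu_{j+1}=\mu_j+z_j$. Then
$\|\cF(\mu_0)\|_h=O(|\delta|)$ and
\[
\cF(\mu_{j+1})=z_j(\cdot+\alpha+\delta)-z_j(\cdot+\alpha)
+z_j\Big(\frac1{m^2}-\frac1{\mu_j\mu_{j+1}}\Big).
\]
Let $h_j=h-4jC_0|\delta|$. Suppose that
$\|\cF(\mu_l)\|_{h_l}\leq2^{-l}\|\cF(\mu_0)\|_h$ for $l\leq j$. Then $\mu_j$
and $\mu_{j+1}$ are $O(|\delta|)$-close to $m$, uniformly in $j$. By the
Cauchy estimate,
\[
\|\cF(\mu_{j+1})\|_{h_{j+1}}
\leq\big(\tfrac14+O(|\delta|)\big)\|\cF(\mu_j)\|_{h_j},
\]
so the induction continues. Stop at $j=\lfloor h/(8C_0|\delta|)\rfloor$ and
take $\Delta=\Delta_{h/2}$.
\end{proof}

For real arguments, define $\phi_\delta$ and $g_\delta$ from $m_\delta$ as in
\S\ref{periodic}. They extend holomorphically to a fixed neighborhood of
$Z\times\T^2$, where they converge to $\phi$ and $g$ as $\delta\to0$. In
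particular their Fourier coefficients decay at a uniform exponential rate. By
\eqref{frame}, the cocycle of $(\alpha',v')=(\alpha+\delta,v+W)$, with
$|W|\leq1$, satisfies
\begin{equation}\label{normal}
B(m_\delta(\theta+\alpha'))^{-1}A'(\theta)B(m_\delta(\theta))
=(\id+Wg_\delta\cN)R_{\phi_\delta}+O(e^{-c/|\delta|})
\end{equation}
for real $\theta$ and real $E$ near $Z$. For $W=0$ this holds in the $C^1$
norm.

\subsection{Passage through resonances}
We now let the angle of rotation cross multiples of $\pi$. For $|z|<1$ put
\[
P(z)=\frac1{\sqrt{1-|z|^2}}\begin{pmatrix}1&z\\\bar z&1\end{pmatrix}.
\]
The following is a weak coupling estimate of Landau--Zener type \cite{Ze}.

\begin{lemma}\label{LZ}
Given $\Lambda\geq1$ and $0<\iota<1$, there are $C,\eta_0,S_0>0$ with the
following property. Let $\varphi:\R\to\R$ have a $\Lambda$-Lipschitz
derivative with values in $[\Lambda^{-1},\Lambda]$. Let $f:\R\to\C$ be $C^1$
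and compactly supported, with $|f(s)|+|f'(s)|\leq\Lambda(1+s^2)^{-1}$. For
$0<\eta\leq\eta_0$, $S\geq S_0$ and $s_j=s_0+j/S$, let
\[
G_j=R_{\varphi(s_j)}P\big(\eta S^{-1/2}f(s_j)\big).
\]
Then every product $G=G_k\cdots G_l$ of consecutive factors has norm at most
$2$. If $[s_l,s_k]$ contains the support of $f$, then
\begin{enumerate}
\item $\|G-R_{\varphi(s_l)+\dots+\varphi(s_k)}\|\leq C\eta$,
\item $|G_{12}|\geq\eta\big(\kappa(t)-\sum_{t'\neq t}\kappa(t')-\iota\big)$
for every zero $t$ of $\sin\varphi$, where $t'$ runs over the other zeros and
$\kappa=|f|\sqrt{\pi/\varphi'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Implied constants depend only on $\Lambda$. We will choose $U\geq1$ large,
then $\eta_0$ small and $S_0$ large. Put $\epsilon=\eta S^{-1/2}$,
$h=\epsilon f$ and $\tau=US^{-1/2}$. A subscript $j$ denotes the value at
$s_j$. The \emph{inner region} $\{|\sin\varphi|<\tau\}$ consists of intervals
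$J_t$ of length $O(\tau)$ around the zeros $t$, which are at least
$\pi/\Lambda$ apart. On the inner region set $z=0$ and $\vartheta=0$. Outside
it set
\[
z=\frac{e^{2i\varphi}h}{1-e^{2i\varphi}},\qquad
\vartheta=\Im(h\bar z)=-\tfrac12|h|^2\cot\varphi.
\]
There $|z|=|h|/(2|\sin\varphi|)$ and
$|z'|=O(\epsilon(1+s^2)^{-1}\sin^{-2}\varphi)$. Consequently
\begin{equation}\label{sums}
\operatorname{Var}z=O(\eta/U),\quad
\sum_j|h_j||z_j|^2=O(\eta^3/U),\quad
\sum_{s_j\text{ inner}}|h_j|=O(U\eta).
\end{equation}

Outside the inner region $e^{2i\varphi}(z+h)=z$, which gives
\[
R_\varphi P(h)P(z)
=P\Big(\frac z{1+\bar hz}\Big)R_{\varphi+\arg(1+h\bar z)}
=P(z)R_{\varphi+\vartheta}+O(|h||z|^2).
\]
Let $\tilde G_j=G_j$ if $s_j$ is inner, and
$\tilde G_j=R_{\varphi_j+\vartheta_j}$ otherwise. By \eqref{sums},
\[
\sum_j\|P(z_{j+1})^{-1}G_jP(z_j)-\tilde G_j\|=O(\eta/U),
\]
and all products of consecutive $\tilde G_j$ have norm $1+O(U\eta)$. This
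proves $\|G\|\leq2$.

Suppose now that $[s_l,s_k]$ contains the support of $f$, so that
$z_l=z_{k+1}=0$. Comparing with an integral and integrating by parts,
\[
\sum_j\vartheta_j
=\frac{\eta^2}2\int\Big(\frac{|f|^2}{\varphi'}\Big)'
\ln\max\{|\sin\varphi|,\tau\}\,ds+O(\epsilon^2/\tau)=O(\eta^2).
\]
Let $\Sigma_j=\sum_{l\leq n<j}(\varphi_n+\vartheta_n)$. Expanding the product
of the $\tilde G_j$ to first order, we obtain
\begin{gather*}
G=R_{\varphi_l+\dots+\varphi_k}\begin{pmatrix}1&F\\\bar F&1\end{pmatrix}
+O(\eta/U+U^2\eta^2),\\
F=\sum_tF_t,\qquad F_t=\sum_{s_j\in J_t}h_je^{-2i\Sigma_j}.
\end{gather*}
On $J_t$ we have $\varphi(s)=\varphi'(t)(s-t)+O(\tau^2)$ modulo $\pi$. So,
with $u_j=S^{1/2}(s_j-t)$,
\[
2\Sigma_j=\text{const}+\varphi'(t)u_j^2+O(U^3S^{-1/2})\pmod{2\pi}.
\]
The $u_j$ have spacing $S^{-1/2}$. Thus, up to a factor of modulus $1$,
\[
F_t=\eta f(t)\int_{|u|<U/\varphi'(t)}e^{-i\varphi'(t)u^2}du
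+O\Big(\frac{\eta\, U^4S^{-1/2}}{1+t^2}\Big).
\]
The integral has modulus $\sqrt{\pi/\varphi'(t)}+O(1/U)$. Summing over $t$
gives (1) and (2).
\end{proof}

\section{The inductive step}

\subsection{}
To use Lemma \ref{LZ}, we need a rotation number that moves with the phase at
comparable rates for all the energies considered.

\begin{defn}
A periodic pair is \emph{$K$-tilted} on an admissible set $Z$ if there are
$\lambda>0$ and coordinates $(x,y)$ on $\T^2$, given by a matrix of
$\GL(2,\Z)$, such that $\alpha=(0,p/q)$ and
\[
\tfrac14\leq\lambda^{-1}\partial_x\rho(E,0,y)\leq2K
\qquad\text{for }E\in Z,\ y\in\T.
\]
\end{defn}

\begin{lemma}\label{tilt}
Let $Z$ be admissible for a periodic pair $(\alpha,v)$. For large primes
$Q<Q'<2Q$ there is a periodic pair $(\alpha',v')$, with an admissible set
$Z'\subset Z$, such that $\alpha'$ generates the grid
$(\frac1Q\Z\times\frac1{Q'}\Z)/\Z^2$ and, as $Q\to\infty$,
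\[
(\alpha',v')\to(\alpha,v),\qquad |Z\setminus Z'|\to0,\qquad
\sup_{Z'\times\T^2}d(m',m)\to0.
\]
If $\bar g\leq K$ on $Z$, then $(\alpha',v')$ is $K$-tilted on $Z'$ for large
$Q$.
\end{lemma}

\begin{proof}
Choose a generator $\alpha'=\alpha+\delta$ of the grid with
$|\delta|=O(1/Q)$. Its order is $q'=QQ'$. Let
$\Psi(E)=\int\phi_\delta\,d\theta$. By \eqref{drho},
$\partial_E\Psi\to-\bar g\leq-1/2$ uniformly on $Z$. The sum of $\phi_\delta$
over an orbit involves only the Fourier modes in $Q\Z\times Q'\Z$. Hence, by
\eqref{normal}, there is $c_1>0$ such that the $q'$-th iterate of the cocycle
of $(\alpha',v)$, written in the frame $B(m_\delta)$, is
\begin{equation}\label{flat}
R_{q'\Psi(E)}+O(e^{-2c_1Q})
\end{equation}
in the $C^1$ norm with respect to $(E,\theta)$.

Complete $x=Q\theta_1+Q'\theta_2$ to coordinates $(x,y)$ by a matrix of
$\GL(2,\Z)$ with entries $O(Q)$. In these coordinates $\alpha'$ has first
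component $0$. Let
\[
\lambda=e^{-c_1Q},\qquad v'=v+\frac\lambda{2\pi}\sin2\pi x,\qquad
Z'=\{E\in Z:|\sin q'\Psi(E)|\geq1/Q\}.
\]
Then $v'\to v$ in $\cV$ and $|Z\setminus Z'|\to0$. The added term is constant
along orbits, so its only effect is to replace $E$ by
$E-\frac\lambda{2\pi}\sin2\pi x$. By \eqref{flat} and \eqref{fixed}, $Z'$ is
admissible for $(\alpha',v')$, and $d(m',m_\delta)=O(Q^3\lambda)$ on
$Z'\times\T^2$. In particular $\rho'=\Psi+O(Q^3\lambda)$, so that
$\sin q'\rho'/\sin q'\Psi\to1$ uniformly there. Differentiating the trace
with respect to $x$ at $x=0$ gives
\[
\sin(q'\rho')\,\partial_x\rho'
=-\lambda\sin(q'\Psi)\,\partial_E\Psi+O(\lambda^2).
\]
Thus $\lambda^{-1}\partial_x\rho'(E,0,y)=\bar g(E)+o(1)$, uniformly on
$Z'\times\T$.
\end{proof}

\subsection{}
We come to the main step. It is essential that its constants depend on $K$
only, and not on the pair.

\begin{prop}\label{kick}
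For every $K\geq1$ there are $c_*,C_*,\eta_*>0$ with the following property.
Let $(\alpha,v)$ be $K$-tilted on $Z$, let $0<\eta<\eta_*$, and set
$\beta=c_*\eta\ln(1/\eta)$. Then there are periodic pairs $(\alpha',v')$
arbitrarily close to $(\alpha,v)$, with admissible sets $Z'\subset Z$, such
that
\[
|Z\setminus Z'|\leq C_*\eta,\qquad I'(Z')\leq(1-\beta)I(Z)+16\beta/K.
\]
\end{prop}

\begin{proof}
We use the coordinates of the definition, with $x\in[-\frac12,\frac12]$, and
write $g_0(E)=g(E,0,0)$. There will be a large integer parameter $T$.
Constants named $C$ depend only on $K$, and inequalities involving them hold
for large $T$. The symbols $O$ and $o$ refer to $T\to\infty$ and may depend
on all the other data. Unless stated otherwise, they are uniform in $E\in Z$
and in the phase.

\smallskip\noindent{\it Step 1: the perturbation.}
Fix a small $\iota>0$. Choose $0<a<1/4$ such that, for $E\in Z$,
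\begin{gather}
\tfrac15<\lambda^{-1}\partial_x\rho(E,x,y)<3K,\quad g(E,x,0)<2g_0(E)
\qquad\text{if }|x|\leq a,\label{strip}\\
\sup_{|x|>a,\ y\in\T}d(m(E,x,y),i)>\Phi(E)-\iota.\label{outside}
\end{gather}
Fix once and for all a real Schwartz function $\psi$, with Fourier transform
supported in $[-\frac34,\frac34]$, which equals $1$ at $0$ and vanishes at
the other integers. (Multiply $\sin\pi t/\pi t$ by a Schwartz function with
spectrum in $[-\frac14,\frac14]$.) Then
$\psi_t(x)=\sum_{n\in\Z}\psi(t(x+n))$ is a trigonometric polynomial of degree
at most $3t/4$.

Let $T\to\infty$ with $pT\equiv-1\pmod q$. Let $D=D(K)\geq1$ be a constant to
be fixed in Step 3, and let $c'>0$ be small. Define
\begin{gather*}
N=\lfloor e^{c'T}\rfloor,\qquad S=\frac N{\lambda T},\qquad
\epsilon=\eta S^{-1/2},\qquad \delta=\Big(\frac1{TN},\frac1{qT}\Big),\\
\chi(x)=(\cos\pi x)^{2T}\psi_{D\lambda T}(x),\qquad
W(x,y)=\epsilon\chi(x)\psi_T(y),
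\end{gather*}
and $(\alpha',v')=(\alpha+\delta,v+W)$. Since $W$ has degree $O(T)$ and is
exponentially small, $(\alpha',v')\to(\alpha,v)$.

The second component $b$ of $\alpha'$ has order $T$ and satisfies
$qb\equiv1/T\pmod1$. So $T\alpha'=(1/N,0)$, and $\alpha'$ has order $TN$. If
$k\neq0$ and $k\cdot\alpha'\in\Z$, then $|k_1|\geq N$ or $|k_2|\geq T$. Such
a $k$ is at distance at least $T/4$ from the Fourier support of $W$. Hence
\begin{equation}\label{mean}
\frac1{TN}\sum_{n=0}^{TN-1}(\phi_\delta+Wg_\delta)(\theta+n\alpha')
=\Psi(E)+O(e^{-cT}),\quad
\Psi=\int(\phi_\delta+Wg_\delta)\,d\theta,
\end{equation}
where $c>0$ does not depend on $c'$. Decreasing $c$, we may assume that the
error in \eqref{normal} is $O(e^{-cT})$, and that so is $W$ on
$\{|x|\geq a/4\}$. We take $c'=c/2$. Then all these errors add up to $o(1)$
over a full period.

\smallskip\noindent{\it Step 2: the product over a period.}
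Every orbit contains a point $\theta_0=(x_0,y_0)$ with $|y_0|\leq1/T$ and
$0\leq x_0+\frac12\leq1/N$. Let $\cM$ be the matrix $A'^{(TN)}(E,\theta_0)$
written in the frame $B(m_\delta(\theta_0))$. We use \eqref{normal}, and group
the factors into blocks of times $jT+l$, $-T/2<l\leq T/2$. The $j$-th block
is centered at $(x_j,y_0)$, where $x_j=x_0+j/N$. In the two incomplete blocks
at the ends, $W$ is negligible.

For a block centered at $\theta=(x,y_0)$, define $\gamma_l$ and $\sigma_l$ by
\[
\gamma_l=(Wg_\delta)(\theta+l\alpha'),\qquad
\sigma_0=0,\qquad \sigma_l-\sigma_{l-1}=\phi_\delta(\theta+l\alpha').
\]
The $l$-th factor is
$R_{\sigma_l}(\id+\gamma_lR_{-\sigma_l}\cN R_{\sigma_l})R_{-\sigma_{l-1}}$.
Inside a block the outer rotations cancel. Between this block and the next
they combine to $R_{\sigma_T}$. The product of the middle terms over the
block, followed by $R_{\sigma_T}$, differs by at most $C(\sum|\gamma_l|)^2$
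from
\begin{equation}\label{block}
R_{\varphi(x)}P(h(x)),\qquad\text{where}\quad
\varphi=\sigma_T+\sum_l\gamma_l,\quad
h=i\sum_l\gamma_le^{-2i\sigma_l}.
\end{equation}

We check the hypotheses of Lemma \ref{LZ} on $\{|x|\leq a\}$, in the variable
$s=\lambda Tx$. In this variable the centers have spacing $1/S$. The quantity
$\sigma_T/T$ is a Riemann sum in $y$, up to shifts of $x$ by at most $1/N$.
The derivatives of $\sum\gamma_l$ are exponentially small. Therefore
\begin{equation}\label{riemann}
T^{-1}\varphi(E,x)\to\int_\T\rho(E,x,y)\,dy\qquad\text{in }C^2.
\end{equation}
By \eqref{strip}, $\frac15\leq\partial_s\varphi\leq3K$, and
$\partial_s^2\varphi=o(1)$.

If $|l|\leq T/2$ and $lb\equiv n/T\pmod 1$, then $l\equiv qn\pmod T$, so
$|l|\leq q|n|$. As $\psi$ decays rapidly, this gives
$\sum_l|l|\,|\psi_T(y_0+lb)|=O(1)$. The weights $|\psi_T(y_0+lb)|$ concentrate
at $y=0$, and their sum is bounded by an absolute constant. By \eqref{strip},
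\begin{equation}\label{gamma}
\sum_l|\gamma_l|\leq C_0\,\epsilon g_0(1+D^2s^2)^{-1},
\end{equation}
with $C_0$ absolute. Let $\zeta(x)\in[0,1]$ be a smooth cutoff, equal to $1$
for $|x|\leq a/2$ and to $0$ for $|x|\geq3a/4$. Put
$f=\zeta h/(\epsilon g_0)$. The $s$-derivatives of $\zeta$ and of
$(\cos\pi x)^{2T}$ are $o(1)$, and that of $g_\delta e^{-2i\sigma_l}$ is
$O((1+|l|)/T)$. It follows that
\[
|f|+|\partial_sf|\leq C(1+s^2)^{-1}.
\]
So Lemma \ref{LZ} applies to the blocks with $|x_j|\leq a$, after extending
$\varphi$ affinely. We use it with $\Lambda=\Lambda(K)$, with $\eta g_0$ in
place of $\eta$, and with $1/(8\sqrt K)$ in place of $\iota$.

Replacing $h$ by $\zeta h$ costs $o(1)$ in total, and turns the remaining
blocks into rotations. By \eqref{gamma}, the errors made in \eqref{block} add
up to at most $C\epsilon^2Sg_0^2=C(\eta g_0)^2$. By \eqref{mean}, the sum of
all the angles is $TN\Psi+o(1)$. Since $g_0$ is bounded below on $Z$, the
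terms $o(1)$ can be absorbed. We conclude that there are $\eta_0$ and $C_1$,
depending only on $K$, such that
\begin{equation}\label{upper}
\|\cM-R_{TN\Psi(E)}\|\leq C_1\eta g_0(E)\qquad\text{if }\eta g_0(E)\leq\eta_0.
\end{equation}

\smallskip\noindent{\it Step 3: a lower bound on one orbit.}
From now on $\theta_0=(-\frac12,0)$, and $\varphi$ refers to this choice.
Then $\gamma_l=0$ for $l\neq0$, so $|f(s)|\to|\psi(Ds)|$ locally uniformly.

Suppose that $|\sin\varphi(E,0)|\leq\iota_1$, where $\iota_1$ is small in
terms of $D$ and $K$. In the variable $s$, the function $\sin\varphi$ then
has a zero $t$ with $|t|\leq8\iota_1\leq1/(2K)$ and $|f(t)|\geq1/2$. So
$\kappa(t)\geq1/(2\sqrt K)$. The zeros are at least $1/K$ apart, and
\eqref{gamma} bounds $\sum_{t'\neq t}\kappa(t')$ by an absolute constant
times $K^2/D^2$. We fix $D$ so that this is at most $1/(8\sqrt K)$, and then
fix $\iota_1$. Decrease $\eta_0$ to absorb the error $C(\eta g_0)^2$. Part
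(2) of Lemma \ref{LZ} gives
\begin{equation}\label{lower}
|\cM_{12}|\geq\frac{\eta g_0(E)}{5\sqrt K}
\qquad\text{if }|\sin\varphi(E,0)|\leq\iota_1
\text{ and }\eta g_0(E)\leq\eta_0.
\end{equation}

\smallskip\noindent{\it Step 4: the loss.}
We may assume $C_1\geq1/\eta_0$. Let
\[
Z'=\{E\in Z:|\sin TN\Psi(E)|\geq3C_1\eta g_0(E)\}.
\]
On $Z'$ we have $\eta g_0\leq\eta_0$. Since \eqref{upper} holds on every
orbit, $Z'$ is admissible for $(\alpha',v')$.

By \eqref{riemann} and \eqref{drho}, the functions $T^{-1}\varphi(\cdot,0)$
and $\Psi$ converge in $C^2$ to functions with nonvanishing derivative. For
integers $(k_1,k_2)\neq0$, an integration by parts shows that
$e^{2i(k_1\varphi(E,0)+k_2TN\Psi(E))}\to0$ weakly in $L^2(Z)$. In other
words,
\begin{equation}\label{equi}
\big(E,\varphi(E,0),TN\Psi(E)\big)\ \text{ equidistributes in }\
Z\times(\R/\pi\Z)^2.
\end{equation}
With \eqref{parseval}, this gives
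$\limsup|Z\setminus Z'|\leq3C_1\eta\int_Zg_0\,dE<10C_1\eta$. We take
$C_*=10C_1$.

\smallskip\noindent{\it Step 5: the gain.}
For $E\in Z'$ let $r(E)=d(m'(\theta_0),m_\delta(\theta_0))$. By \eqref{fixed}
and \eqref{upper}, $\tanh r\leq1/2$, so $r<1$. We claim that for almost every
$E\in Z$, and for all $T$ large enough in terms of $E$,
\begin{equation}\label{add}
E\in Z'\quad\Longrightarrow\quad\Phi'(E)\geq\Phi(E)+r(E)-2\iota.
\end{equation}
By \eqref{drho}, for all but countably many $E$, the number
$\rho(E,\theta)/\pi$ is irrational at every rational point $\theta$. Fix such
an $E$. By \eqref{outside} there is a rational point $\theta_*$ in
$\{|x|>a\}$ with $d(m(\theta_*),i)>\Phi(E)-\iota$. The $\alpha'$-orbit of
$\theta_0$ contains points $\theta^T\to\theta_*$. We can reach $\theta^T$
from $\theta_0$, forwards or backwards, in less than a period and without
entering $\{|x|\leq a\}$. Along the way the product of the matrices
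\eqref{normal} is a rotation up to $o(1)$. Hence
\[
d(m'(\theta^T),m(\theta_*))=r(E)+o(1).
\]
For fixed $j$, $A'^{(jq)}(\theta^T)$ converges to $A^{(q)}(\theta_*)^j$, and
$A^{(q)}(\theta_*)$ acts on $\HH$ as an irrational rotation about
$m(\theta_*)$. So for some $j$, bounded independently of $T$, the point
$m'(\theta^T+jq\alpha')$ is $\iota$-close to a point farthest from $i$ on the
circle of radius $r(E)$ about $m(\theta_*)$. This proves \eqref{add}.

Since $e^{-r}\leq1-r/2$, dominated convergence now gives
\begin{equation}\label{almost}
I'(Z')\leq e^{2\iota}\Big(I(Z)-\frac12\int_{Z'}re^{-\Phi}\,dE\Big)+o(1).
\end{equation}
Let $Y=\{E\in Z:K^{-1}\leq g_0(E)\leq K\}$. By \eqref{parseval},
$|Z\setminus Y|\leq5\pi/K$. Suppose that
\[
E\in Y,\qquad|\sin\varphi(E,0)|\leq\iota_1,\qquad
|\sin TN\Psi(E)|\geq3C_1K\eta.
\]
Then $E\in Z'$, and \eqref{fixed}, \eqref{upper} and \eqref{lower} give
\[
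r(E)\geq\frac{\eta}{10K^{3/2}|\sin TN\Psi(E)|}.
\]
Average this bound over the two angles, using \eqref{equi}. For suitable
$c_*$ and $\eta_*$, depending only on $K$, we get
\[
\liminf\frac12\int_{Z'}re^{-\Phi}\,dE
\geq c_*\eta\ln\frac1\eta\int_Ye^{-\Phi}\,dE
\geq\beta\Big(I(Z)-\frac{5\pi}K\Big).
\]
Insert this in \eqref{almost}. Since $5\pi<16$, the result follows when
$\iota$ is small and $T$ is large.
\end{proof}

\subsection{}
The ratio $\beta/\eta$ of gain to loss is unbounded as $\eta\to0$. Repeating
the last two steps therefore gives any amount of growth at an arbitrarily
small cost.

\begin{prop}\label{growth}
Let $Z$ be admissible for a periodic pair $(\alpha,v)$, and let $M>0$. There
are periodic pairs $(\alpha',v')$ arbitrarily close to $(\alpha,v)$, with
admissible sets $Z'\subset Z$, such that
\begin{enumerate}
\item $|Z\setminus Z'|<1/M$,
\item $k\cdot\alpha'\notin\Z$ for $0<|k|\leq M$,
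\item $\max_nd(m'(E,\theta+n\alpha'),i)>M$ for all $E\in Z'$ and
$\theta\in\T^2$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $K$ large. Then take $\eta<\eta_*$ so small that $\beta<1$ and that
$J=\lceil\beta^{-1}\ln K\rceil$ satisfies $2JC_*\eta\leq1/K$. Starting from
$(\alpha,v)$ and $Z$, we construct pairs $(\alpha_j,v_j)$ and admissible sets
$Z_j$, $0\leq j\leq J$. Each pair can be taken as close as we wish to the
previous one.

Given the $j$-th pair, let $Z_j^*=\{E\in Z_j:\bar g_j(E)\leq K\}$. Apply
Lemma \ref{tilt} to $Z_j^*$, and then Proposition \ref{kick}. This yields
$(\alpha_{j+1},v_{j+1})$ and $Z_{j+1}\subset Z_j^*$ with
\[
|Z_j^*\setminus Z_{j+1}|\leq2C_*\eta,\qquad
I_{j+1}(Z_{j+1})\leq(1-\beta)I_j(Z_j)+17\beta/K.
\]
Thus $I_J(Z_J)\leq2\pi(1-\beta)^J+17/K\leq24/K$.

It remains to bound the sets $Z_j\setminus Z_j^*$. Their interiors $O_j$ are
disjoint and differ from them by finite sets, and
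$\nu_j(O_j)\geq K|O_j|/\pi$. The $\nu$-measure of an open set is a lower
semicontinuous function of the pair. So we can choose the later pairs in such
a way that $\nu_J(O_j)\geq K|O_j|/4$ for every $j<J$. As $\nu_J$ is a
probability measure, $\sum|O_j|\leq4/K$. Hence $|Z\setminus Z_J|\leq5/K$.

The subset of $Z_J$ on which $\Phi_J\leq M+1$ has measure at most
$24e^{M+1}/K$. For large $K$ there is therefore an admissible
$\tilde Z\subset Z_J$ with $|Z\setminus\tilde Z|<1/M$ on which $\Phi_J>M+1$.
Apply Lemma \ref{tilt} once more, to $\tilde Z$. The new orbits are
translates of an arbitrarily fine grid, and the new section is uniformly
close to $m_J$. This gives (1), (2) and (3).
\end{proof}

\section{Proof of Theorem \ref{main}}

The next lemma ensures that no part of the absolutely continuous spectrum
escapes the construction.

\begin{lemma}\label{generic}
Let $(\alpha,v)$ be a periodic pair with $q\geq3$. After adding to $v$ an
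arbitrarily small trigonometric polynomial, $\cE\cup\cH$ has full measure in
$\R$.
\end{lemma}

\begin{proof}
Let $X(t)=\left(\begin{smallmatrix}t&-1\\1&0\end{smallmatrix}\right)$ and
$\Gamma=\{t\in\R^q:X(t_q)\cdots X(t_1)=\pm\id\}$. The map
\[
(t_1,t_2,t_3)\mapsto X(t_3)X(t_2)X(t_1)=
\begin{pmatrix}t_1t_2t_3-t_1-t_3&1-t_2t_3\\t_1t_2-1&-t_2\end{pmatrix}
\]
is a local diffeomorphism into $\SL(2,\R)$ where $t_2\neq0$, and $\Gamma$ is
invariant under cyclic permutations. So $\Gamma\setminus\{0\}$ is a
submanifold of codimension $3$, while $\{0\}$ has codimension $q\geq3$.

Let $\mathcal P$ be a finite dimensional space of real trigonometric
polynomials that can take arbitrary values on any orbit. For fixed $E$, the
map $(W,\theta)\mapsto(E-(v+W)(\theta+n\alpha))_{0\leq n<q}$ is a submersion
$\mathcal P\times\T^2\to\R^q$. The preimage of $\Gamma$ has dimension less
than $\dim\mathcal P$, so it projects to a null subset of $\mathcal P$. By
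Fubini's Theorem, almost every $W$ has the following property: for almost
every $E$, the matrix $A^{(q)}(E,\theta)$ of $(\alpha,v+W)$ is never
$\pm\id$.

If such an $E$ is not in $\cE\cup\cH$, then $A^{(q)}(E,\theta)$ is a
nontrivial parabolic matrix for some $\theta$. By Floquet theory, $E$ is a
simple root of $(\tr A^{(q)}(\cdot,\theta))^2=4$. So it is one of the
countably many endpoints of components of $\cH$.
\end{proof}

We may assume $\varepsilon<1$, so that $\cZ\subset[-3,3]$ whenever
$\|v\|_w<\varepsilon$. Let $\cB_n(\theta)$ be the set of $E$ for which some
unit vector $\xi\in\R^2$ satisfies $\|A^{(k)}(E,\theta)\xi\|\leq n$ for all
$k\geq0$, or for all $k\leq0$. This is a closed condition on
$(\alpha,v,\theta,E)$. Hence, for compact $Z$, the quantity
$\sup_\theta|\cB_n(\theta)\cap Z|$ is upper semicontinuous in $(\alpha,v)$.

Take a rational $\alpha_0$ of order at least $3$ in the given open set, and
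$v_0=0$. For this pair $\cE$ is $(-2,2)$ minus a finite set, so there is an
admissible $Z_0$ with $|Z_0|>4-\varepsilon/2$. Let
$\cU_0\subset\T^2\times\cV$ be a closed ball about $(\alpha_0,0)$ on which
$\alpha$ stays in the given open set and $\|v\|_w<\varepsilon$.

We construct nested closed balls $\cU_n$, with radii tending to $0$, centered
at periodic pairs $(\alpha_n,v_n)$ with $q\geq3$. These pairs come with
admissible sets $Z_n$ such that
$|Z_{n-1}\setminus Z_n|<2^{-n-1}\varepsilon$, and every
$(\alpha,v)\in\cU_n$, $n\geq1$, satisfies:
\begin{itemize}
\item[(a)] $k\cdot\alpha\notin\Z$ for $0<|k|\leq n$,
\item[(b)] $L<1/n$ on $Z_n$,
\item[(c)] $\sup_\theta|\cB_n(\theta)\cap Z_n|<1/n$,
\item[(d)] $|\cZ\setminus Z_n|<1/n$ if $\alpha$ is nonresonant.
\end{itemize}

Suppose that $\cU_{n-1}$ has been constructed. Perturb $v_{n-1}$ by Lemma
\ref{generic}, so little that the pair stays in the interior of $\cU_{n-1}$
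and $Z_{n-1}$ stays admissible. Choose an admissible $Z\supset Z_{n-1}$ and a
compact $F\subset\cH$ with $|[-3,3]\setminus(Z\cup F)|<1/(3n)$. By
compactness there are finitely many phases $\theta_j$ such that
$\sum_j\|A^{(kq)}(E,\theta_j)\|\to\infty$ uniformly on $F$ as $k\to\infty$.
Fix a large $k$ and use \eqref{kotani}. We find an open neighborhood
$\cU\subset\cU_{n-1}$ of the pair in which $|\cZ\cap F|<1/(3n)$ whenever the
frequency is nonresonant.

Apply Proposition \ref{growth} to $Z$, with $M$ large, to get
$(\alpha_n,v_n)\in\cU$ and $Z_n\subset Z$. Then $q\geq3$, the bound on
$|Z_{n-1}\setminus Z_n|$ holds, and (d) holds throughout $\cU$. Condition (a)
holds near $(\alpha_n,v_n)$. So does (b), because for this pair the matrices
$A^{(k)}$ are bounded on $Z_n\times\T^2$, uniformly in $k$.

It suffices to check (c) at $(\alpha_n,v_n)$. Fix $\theta$. By \eqref{drho},
$\rho(E,\theta)/\pi$ is irrational for all but countably many $E\in Z_n$. For
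such an $E$, choose $k_0$ with $d(m(\theta+k_0\alpha_n),i)>M$. By
\eqref{frame},
\[
A^{(k_0+jq)}(\theta)
=B(m(\theta+k_0\alpha_n))\,R_{\sigma+jq\rho}\,B(m(\theta))^{-1},
\]
with $\sigma$ independent of $j$. These angles are dense modulo $2\pi$ as
$j\to+\infty$, and also as $j\to-\infty$. So for every unit vector
$\xi\in\R^2$, the supremum of $\|A^{(k)}(\theta)\xi\|^2$ over either
half-line is at least $e^{M-d(m(\theta),i)}$. If $E\in\cB_n(\theta)$, it
follows that $e^{d(m(\theta),i)}\geq e^M/n^2$. By \eqref{gg} and
\eqref{parseval}, $\int_\cE e^{d(m(\theta),i)}dE\leq4\pi$. Hence
$|\cB_n(\theta)\cap Z_n|\leq4\pi n^2e^{-M}$, which gives (c) for large $M$.
We take for $\cU_n$ a small ball about $(\alpha_n,v_n)$.

Let $(\alpha,v)$ be the common point of the balls $\cU_n$. By (a), $\alpha$
is nonresonant. By (b), $\cZ$ contains $\bigcap_nZ_n$, which has measure
greater than $4-\varepsilon$. By (c) and (d),
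$|\cB_n(\theta)\cap\cZ|<2/n$ for all $n$ and $\theta$. The sets
$\cB_n(\theta)$ increase with $n$, so each of them meets $\cZ$ in a null set.
Finally, if $H_\theta u=Eu$ has a nonzero solution that is bounded on a
half-line, then it has a real one, and $E$ belongs to some $\cB_n(\theta)$.
\qed

\end{document}
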